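\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bJ}{\mathbf J}

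\title{The weighted fundamental lemma for \\ unitary symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be an unramified quadratic extension of local fields. We prove the endoscopic fundamental lemma for weighted orbital integrals on $U_n\backslash \GL_n(E)/U_n$, for every pair of spherical functions. It contains the weighted fundamental lemma for the tangent spaces of both unitary Friedberg--Jacquet varieties. The field $F$ has odd characteristic $p>n$, or is $p$-adic with $p$ large in terms of $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a nonarchimedean local field whose residue field has odd cardinality $q$, and let $E$ be its unramified quadratic extension. Write $\Herm_n$ for the space of hermitian $n\times n$ matrices and $\Herm_n^\circ$ for the invertible ones. The group $\GL_n(E)$ acts on pairs of hermitian matrices by
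\begin{equation}\label{action}
(y,y')\longmapsto (g^{-1}y\,(g^*)^{-1},\ g^*y'g).
\end{equation}
Since $\Herm_n^\circ$ is a union of two symmetric spaces $U\backslash\GL_n(E)$, the orbits of invertible pairs index the geometric side of the relative trace formula for unitary periods.

Let $P\in F[T]$ be monic and separable of degree $n$, with $P(0)\neq0$. The pairs for which $yy'$ has characteristic polynomial $P$ form a stable orbit. Call an irreducible factor of $P$ {\em hyperbolic} if it becomes reducible over $E$, and write
\begin{equation}\label{datum}
P=P_+P_-P_1\cdots P_d,
\end{equation}
where $P_1,\dots,P_d$ are all the hyperbolic factors. We call (\ref{datum}) a {\em datum of type $(n,d)$}. The choice of $P_-$ is an endoscopic datum: it attaches a sign $\kappa$ to each orbit in the stable orbit. The stabilizer of a point is a torus of split rank $d$. When $d>0$ the corresponding terms of a trace formula have to be truncated, and the orbital integral acquires a weight, the volume of a $d$-dimensional polytope. To stabilize those terms one needs a weighted fundamental lemma.

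For groups the corresponding identities are now theorems. The unweighted lemma is due to Laumon and Ng\^o \cite{LN} for unitary Lie algebras and to Ng\^o \cite{N} in general. The weighted lemma, conjectured by Arthur \cite{A02}, was proved by Chaudouard and Laumon \cite{CL} for split groups and by Halleck-Dub\'e \cite{HD} in general. These proofs rest on the geometry of the Hitchin fibration.

Less is known for symmetric spaces. Leslie \cite{Le} proved the endoscopic fundamental lemma for the tangent space of $U_{2n}/U_n\times U_n$. He deduced it from an identity for (\ref{action}) in which one test function is the unit and the other is a Hecke translate of the unit. Hameister and Leslie \cite{HL} recently treated the tangent space of $U_{2n}/\GL_n(E)$, by means of a relative Hitchin fibration. Neither result involves weights, so they give access only to elliptic terms. The one weighted lemma for symmetric spaces that we know of concerns the Guo--Jacquet comparison \cite{Li}, where there is no endoscopy.

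Here we prove the weighted lemma for (\ref{action}), for all spherical functions in both variables.

To describe the test functions we use Hironaka's transform (section \ref{sph_sec}). It identifies the compactly supported $\GL_n(\cO_E)$-invariant functions on $\Herm_n^\circ$ with the symmetric Laurent polynomials in $z_1,\dots,z_n$. For a Laurent series $\alpha\in\C((z))$ and each $n$, let $\phi_\alpha$ be the function with transform $\alpha(z_1)\cdots\alpha(z_n)$. Already for Laurent polynomials $\alpha$ these functions span the whole spherical module. Fix $\alpha,\beta\in\C((z))$. For $I\subset\{1,\dots,d\}$ put $P_I=\prod_{i\in I}P_i$, and let
$$J(P_+,P_-,P_I)$$
denote the weighted $\kappa$-orbital integral of $\phi_\alpha\otimes\phi_\beta$ at $P_+P_-P_I$ (Definition \ref{J_def}). We set $J(1,1,1)=1$.

\begin{theorem}\label{main}
Assume that $F$ has characteristic $p>\max(2,n)$. For every datum of type $(n,d)$ and all $\alpha,\beta\in\C((z))$,
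\begin{equation}\label{main_eq}
\sum_I J(P_+,P_-,P_I)\,J(1,1,P_{I^c})=\sum_I J(P_+,1,P_I)\,J(1,P_-,P_{I^c}).
\end{equation}
\end{theorem}

This can be put in the shape of Arthur's conjecture. In the algebra $\C[e_1,\dots,e_d]/(e_1^2,\dots,e_d^2)$ set $e_I=\prod_{i\in I}e_i$ and $\bJ(P_+,P_-)=\sum_IJ(P_+,P_-,P_I)e_I$. Define stable weighted integrals $\sigma^\pm$ by
$$
\sum_I\sigma^+(P_+P_I)e_I=\frac{\bJ(P_+,1)}{\bJ(1,1)^{1/2}},\qquad
\sum_I\sigma^-(P_-P_I)e_I=\frac{\bJ(1,P_-)}{\bJ(1,1)^{1/2}},
$$
using the square root with constant term $1$. The theorem says that $\bJ(P_+,P_-)\bJ(1,1)=\bJ(P_+,1)\bJ(1,P_-)$, or equivalently that
\begin{equation}\label{stable}
J(P_+,P_-,P_1\cdots P_d)=\sum_I\sigma^+(P_+P_I)\,\sigma^-(P_-P_{I^c}).
\end{equation}
The subsets $I$ index the elliptic endoscopic spaces which contain the given endoscopic space of a Levi subgroup.

\begin{cor}\label{FJ_cor}
Under the same assumption on $F$, the identities (\ref{main_eq}) and (\ref{stable}) hold for the characteristic function of the integral points in the tangent space of $U_{2n}/\GL_n(E)$, and in that of $U_{2n}/U_n\times U_n$.
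\end{cor}

\begin{cor}\label{padic_cor}
There is a constant $p_n$, depending only on $n$, such that Theorem \ref{main} and Corollary \ref{FJ_cor} hold for all $p$-adic fields with $p>p_n$.
\end{cor}

Theorem \ref{main} overlaps with earlier work in the following cases. For the {\em unit pair} $(\alpha,\beta)=(1,(1-z)^{-1})$ it is the lemma for unitary Lie algebras, of \cite{LN} when $d=0$ and of \cite{HD} when $d>0$. When $d=0$, the test functions of \cite{Le} are those with $\alpha=1$ and $\beta$ even, and the test function of \cite{HL} has $\alpha=\beta=(1-z)^{-1}$. We use none of these results, and no sheaf theory, so we obtain elementary proofs in these cases too.

Our method resembles that of Labesse's elementary functions \cite{Lab}, in the form in which Haines \cite{H} applies it to central elements. There one first inserts into a trace formula functions which are concentrated near a very regular element, and for which both sides are explicit. One then separates the resulting identity according to the spectral parameter. Finally one uses that a central element acts on each piece by a scalar.

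We use Poisson summation over $\F_q(t)$ as the trace formula. Our elementary functions produce an inversion formula for a single stable orbit (Proposition \ref{inversion}). The central elements are those of the endoscopic Lie algebra, which translate the roots of $P_-$. On the dual side they act by scalars, and these scalars equal $1$ on every term where the fundamental lemma could fail. Hence the global error term is periodic, and we may translate $P_-$ to a position where the lemma is obvious. This settles the unit pair. The same inversion formula shows that the lemma is preserved by the Fourier transform, and Fourier transforms generate all spherical functions.

Several ideas are borrowed. Highly oscillating test functions at an auxiliary place were used by Waldspurger \cite{W} to show that transfer commutes with the Fourier transform, and Chaudouard \cite{Ch} extended that argument to weighted integrals. Rigidifying the global torus at one place is a device of \cite{N,CL}. The splitting formula and its stabilization follow Arthur \cite{A88,A99}. Mao and Wan \cite{MW} generate spherical matchings from the unit by Fourier transforms, in the setting of Kloosterman integrals.

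The integrals are defined in section \ref{not_sec}. Section \ref{sph_sec} treats spherical functions and their constant terms, and section \ref{desc_sec} contains the descent and splitting formulas. In section \ref{red_sec} we set up the induction and dispose of the easy cases. The elementary functions are studied in section \ref{elem_sec} and inserted into the trace formula in section \ref{glob_sec}. Theorem \ref{main} is proved in section \ref{proof_sec}, and its corollaries in section \ref{cor_sec}.

\section{Further notation}\label{not_sec}

In this section $F$ is a local or global field and $E$ is a quadratic \'etale $F$-algebra with character $\eta$. If $F$ is local, then $E$ is unramified or split, $\varpi$ is a uniformizer of $\cO=\cO_F$, and $K_n=\GL_n(\cO_E)$. When $E$ is split we consider only the unit pair, which is then $1_{\GL_n(\cO)}\otimes1_{M_n(\cO)}$.

\subsection{Orbits}
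A pair $(y,y')$ with $y$ invertible amounts to a nondegenerate hermitian form $h=y^{-1}$ together with the element $x=yy'$ of the space $\mathfrak h(h)$ of self-adjoint operators. For an $\cO_E$-lattice $\Lambda$, write $\Lambda^\vee$ for its $h$-dual and $h|\Lambda$ for a Gram matrix. If $\Lambda=g\cO_E^n$, the right side of (\ref{action}) is $(h|\Lambda^\vee,hx|\Lambda)$. Thus $K_n$-invariant functions of pairs are functions of isomorphism classes of triples $(\Lambda,h,x)$.

Given a separable monic $P$ with derivative $\dot P$, let $L=F[T]/P$, let $x\in L$ be the class of $T$, and let $V=L\otimes_FE$. For $c\in L^\times$ put
$$h_c(u,u')=\tr_{V/E}\big(c\,\bar uu'/\dot P(x)\big).$$
The orbits with characteristic polynomial $P$ are those of the $(h_c,x)$, for $c\in\mathfrak D=L^\times/\Nm V^\times$. Each has as stabilizer the torus $S$ of elements of $V^\times$ of norm $1$ in $L$. The form $h_1$ has determinant $\pm1$ in the basis $1,x,\dots,x^{n-1}$. If $P$ is integral, $\cO_E[x]$ is self-dual for $h_1$. This base point, the Kostant section, normalizes our transfer factors.

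\subsection{The dual torus}
Let $\Omega$ be the set of roots of $P$ in a separable closure $F^s$. The Galois invariants in the dual torus of $S$ form the group
$$D=\{s:\Omega\to\C^\times\mid s(\gamma\omega)=s(\omega)^{\eta(\gamma)}\text{ for }\gamma\in\mathrm{Gal}(F^s/F)\}.$$
Let $B$ be its identity component. A field factor $L_j$ of $L$ contributes to $D$ a factor $\{\pm1\}$ if $L_j\otimes E$ is a field, and a factor $\C^\times$ otherwise. Put $\langle s,c\rangle=\prod\eta(\Nm_{L_j/F}c_j)$, the product being over the factors of the first kind on which $s=-1$. If $F$ is local, this identifies $D/B$ with the dual of $\mathfrak D$. If $F$ is global, we have $D\subset D_v$ for each place $v$. By class field theory, $\mathfrak D$ is then the annihilator of $D/B$ in $\bigoplus_v\mathfrak D_v$.

Given a datum (\ref{datum}), we let $\kappa\in D$ be $-1$ on the roots of $P_-$ and $1$ elsewhere.

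\subsection{Weighted orbital integrals}
An element $\lambda\in X_*(B)_\R$ is a real function on $\Omega$. The space $V\otimes_FF^s$ is a sum of lines, one for each root $\omega$ and each of the two homomorphisms $E\to F^s$. Give these two lines the weights $\lambda(\omega)$ and $-\lambda(\omega)$. We obtain a grading $V=\bigoplus_rV_r$ by ideals, and $h_c(V_r,V_{r'})=0$ unless $r+r'=0$.

Let $F$ be local. For a lattice $\Lambda\subset V$ put $\gr_r\Lambda=(\Lambda\cap V_{\le r})/(\Lambda\cap V_{<r})$ and
$$H_\Lambda(\lambda)=\sum_rr\log\vol(\gr_r\Lambda),$$
where the maximal order of $V_r$ has volume $1$. This is the support function of a convex polytope $\Pi(\Lambda)\subset X^*(B)_\R$, a projection of Arthur's polytope for $\GL(V)$. It is linear on each chamber cut out by the hyperplanes $\lambda(\omega)=\lambda(\omega')$. Multiplying $\Lambda$ by an element of $V^\times$ translates $\Pi(\Lambda)$. So does replacing $\Lambda$ by $\Lambda^\vee$, because $\gr_r\Lambda^\vee$ is dual to $\gr_{-r}\Lambda$. For any complex torus $B'$, volumes in $X^*(B')_\R$ are normalized by giving $X^*(B')$ covolume $1$.

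\begin{defn}\label{J_def}
For $s\in D$ and $K_n$-invariant functions $\phi,\phi'$ with bounded support in $\Herm_n$, put
$$
J(P,s)=|\disc P|^{1/2}\sum_{c\in\mathfrak D}\langle s,c\rangle\sum_{\Lambda\bmod S(F)}\frac{\phi(h_c|\Lambda^\vee)\,\phi'(h_{cx}|\Lambda)}{\vol(\mathrm{Stab}_{S(F)}\Lambda)}\,\vol\Pi(\Lambda),
$$
where the maximal compact subgroup of $S(F)$ has volume $1$. For $\phi=\phi_\alpha$ and $\phi'=\phi_\beta$ we write $J(P_+,P_-,P_I)=J(P_+P_-P_I,\kappa)$.
\end{defn}

The inner sum is an integral over $S(F)\backslash\GL_n(E)$ with $\vol K_n=1$. As usual for regular semisimple orbits, it is a finite sum and is locally constant in the datum.

\subsection{The global field}
Let $k$ be a finite field of characteristic $p$, with quadratic extension $k_2$. We use $\F=k(t)$ and its extension $k_2(t)$. The places $0$ and $\infty$ are inert. Let $\psi$ be a character of $\A/\F$ attached to $dt$. Its conductor is $\cO_v$ at each finite place, and $t^{-2}\cO_\infty$ at $\infty$. At places $v\neq0,\infty$ the test function is always the unit pair.

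For $P\in\F[T]$ and $s\in D$ we define $J_\A(P,s)$ by the adelic version of Definition \ref{J_def}. The polytope of an adelic lattice is the Minkowski sum of the projections of the $\Pi(\Lambda_v)$ to $X^*(B)_\R$. Omitting the place $\infty$ gives $J^\infty(P,s)$.

\section{Spherical functions on hermitian matrices}\label{sph_sec}

In this section $F$ is local and $E$ is a field. Put $\tau=-q^{-1}$.

\subsection{Review of Hironaka's transform}
The $K_n$-orbits on $\Herm_n^\circ$ are represented by the diagonal matrices $\varpi^\mu$ with $\mu_1\ge\dots\ge\mu_n$. Let $1_\mu$ be their characteristic functions and let $\cS_n$ be the span of these, graded by $\val\det$. Define
$$\widehat{1_\mu}=\tau^{\sum(i-1)\mu_i}\,\mathsf P_\mu(z_1,\dots,z_n;\tau),$$
where $\mathsf P_\mu$ is the Hall--Littlewood polynomial. This is a graded isomorphism of $\cS_n$ onto the symmetric Laurent polynomials. It extends degree by degree to invariant functions with bounded support. By \cite[III.4, Example 1]{Mac}, the transform of $1_{\Herm_n(\cO)}$ is $\prod(1-z_i)^{-1}$. So the unit pair is the characteristic function of the triples with $\Lambda^\vee=\Lambda\supset x\Lambda$.

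Splitting the variables into two groups defines $\Delta:\cS_{a+b}\to\cS_a\otimes\cS_b$, and $\Delta\phi_\alpha=\phi_\alpha\otimes\phi_\alpha$. For $\phi\in\cS_n$ put
\begin{equation}\label{star}
\phi^*(y)=\phi(y^{-1})\,|\det y|^{-n}\,\eta(\det y)^{n-1}.
\end{equation}
Since $\mathsf P_{(-\mu_n,\dots,-\mu_1)}(z)=\mathsf P_\mu(z^{-1})$, the transform of $\phi^*$ is $\hat\phi(q^{-1}z^{-1})$.

Let $\cF$ be the Fourier transform on $\Herm_n$ for the pairing $\tr(yy')$, a character of conductor $\cO$, and the self-dual measure. On $K_n$-invariant functions $\cF^2=1$. Let $v_1(y)+\dots+v_j(y)$ be the valuation of the $j$-th leading principal minor of $y$, and put
$$M(\phi,z)=\int_{\Herm_n}\phi(y)\prod_j(q\tau^{j-n}z_j)^{v_j(y)}\,dy.$$

\begin{prop}[Hironaka]\label{hironaka}
For $\phi\in\cS_n$ we have $M(\phi,z)=M(1_0,z)\hat\phi(z)$ and
\begin{equation}\label{fe}
\widehat{\cF\phi}(z)=\hat\phi(q^{-1}z^{-1})\prod_{i=1}^n\frac{1-q^{-1}z_i^{-1}}{1-z_i}.
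\end{equation}
\end{prop}

After a change of variables, the first formula is the explicit formula for spherical functions of \cite{Hi99}. The functional equation of \cite{Hi98} says that the ratio of $M(\cF f,z)$ to $M(f,(q^{-1}z_n^{-1},\dots,q^{-1}z_1^{-1}))$ is a rational function independent of the invariant Schwartz function $f$. Evaluating it at $f=1_{\Herm_n(\cO)}$ gives (\ref{fe}). These papers concern $p$-adic fields. But each coefficient of either formula involves only a finite quotient of $\cO$, and such a quotient is always a quotient of a $p$-adic ring of integers. So the formulas also hold in characteristic $p$.

\subsection{Generation by Fourier transforms}

\begin{lemma}\label{generate}
Let $\mathcal V\subset\cS_n$ be a subspace containing $1_0$. Suppose that for each $\phi\in\mathcal V$, all homogeneous components of $\cF\phi$ lie in $\mathcal V$. Then $\mathcal V=\cS_n$.
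\end{lemma}

\begin{proof}
We identify functions with their transforms. Put $e=z_1\cdots z_n$, and let $g_m$ be the component of degree $m$ of $\prod(1-qz_i)/(1-z_i)$. The product in (\ref{fe}) is $(-q)^{-n}e^{-1}\sum_mg_m$. So if $\phi\in\mathcal V$ is homogeneous, then $e^{-1}g_m\phi^*\in\mathcal V$ for all $m$. Using this first with $0$ and then with $m$, we get $g_m\phi\in\mathcal V$. The $g_m$ generate the ring of symmetric polynomials, since
$$\log\sum_mg_m=\sum_{m\geq1}\frac{1-q^m}{m}\sum_iz_i^m.$$
Hence $\mathcal V$ contains $e^m$ for all $m\ge0$, then $e^{-m-1}$, and then all multiples of $e^{-m-1}$ by symmetric polynomials.
\end{proof}

\subsection{Constant terms}
Grade $E^n$ by coordinate subspaces $V_r$ with $\dim V_r=\dim V_{-r}$. Then $\Herm_n=\mathfrak n_-\oplus\mathfrak r\oplus\mathfrak n_+$, according to the sign of $r+r'$ on the block $(r,r')$. We have
$$\mathfrak r=\Herm_{n_0}\times\prod_{r>0}M_{n_r}(E),\qquad n_r=\dim V_r.$$
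The two constant terms of $\phi$ are the functions $\phi^\pm(y)=\int_{\mathfrak n_\pm}\phi(y+\nu)\,d\nu$ on $\mathfrak r$.

\begin{lemma}\label{ct}
There are functions $\phi_\alpha^{\rm lin}$ on the groups $\GL_m(E)$, invariant under conjugate transpose, such that for every grading
$$\phi_\alpha^+=\phi_\alpha^-=\phi_\alpha\otimes\bigotimes_{r>0}\phi_\alpha^{\rm lin}.$$
\end{lemma}

\begin{proof}
By transitivity we may assume that there is one positive weight, of multiplicity $m$. Constant terms of invariant functions are bi-invariant under $\GL_m(\cO_E)$ on the factor $M_m(E)$, hence invariant under conjugate transpose. An element of $K_n$ interchanges $V_r$ and $V_{-r}$, so $\phi^+=\phi^-$.

Let $\mathrm{ct}$ denote the constant term map in the case $n=2m$. We claim that $\phi^+=(1\otimes\mathrm{ct})\Delta\phi$ for all $\phi\in\cS_n$. This holds for $1_0$. Both sides respect the grading by $\val\det$. Both commute with the Fourier transform: for constant terms we have $\cF(\phi^+)=(\cF\phi)^-$ by Fourier inversion, and for $\Delta$ we use (\ref{fe}). The claim now follows from Lemma \ref{generate}. Take $\phi_\alpha^{\rm lin}=\mathrm{ct}(\phi_\alpha)$.
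\end{proof}

\section{Descent formulas}\label{desc_sec}

\subsection{Layers}
Let $F$ be local. If $E$ is a field, consider a factorization into monic polynomials
\begin{equation}\label{layer}
P=P^+P^-\prod_jQ_j\bar Q_j,\qquad P^\pm\in F[T],\quad Q_j\in E[T],\quad\deg Q_j>0.
\end{equation}
The corresponding {\em layer} is the set of $s\in D$ which equal $\pm1$ on the roots of $P^\pm$ and are constant on the roots of each $Q_j$. If $E$ is split, we use instead the factorizations $P=\prod Q_j$ in $F[T]$, and put $P^\pm=1$. A layer containing $1$ is called a {\em flat}. Flats are subtori of $B$, and each layer is a coset of a flat. The spaces $X_*(C)_\R$, for flats $C$, are the intersections of the hyperplanes $\lambda(\omega)=\lambda(\omega')$.

\subsection{Descent of weighted orbital integrals}
Let $C$ be a flat and let $\xi\in X_*(C)_\R$ be generic. The face of $\Pi(\Lambda)$ on which $\xi$ is maximal is $\Pi(\gr\Lambda)$, for the grading defined by $\xi$. It lies in a translate of $X^*(B/C)_\R$. Define $J(P,s;C)$ as in Definition \ref{J_def}, with the volume of this face as weight. The test function is $\phi_\alpha\otimes\phi_\beta$.

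\begin{prop}\label{descent}
If $C$ corresponds to $P^+$ and $(Q_j)$, then
$$J(P,s;C)=J(P^+,s)\prod_jJ^{\rm lin}(Q_j),$$
where $J^{\rm lin}(Q)$ depends only on $\{Q,\bar Q\}$, $\alpha$ and $\beta$. In particular $J(P,s;C)$ does not depend on $\xi$.
\end{prop}

\begin{proof}
Choose a basis of $V$ adapted to the grading. Let $R\subset\GL(V)$ be the stabilizer of the grading and $RU$ that of the filtration $V_{\le r}$. Apply the Iwasawa decomposition $RUK_n$. The weight depends only on the component in $R$.

For $(y,y')\in\mathfrak r\times\mathfrak r$ with characteristic polynomial $P$, the orbit map identifies $U$ with $(y,y')+\mathfrak n_-\times\mathfrak n_+$. To compute its Jacobian, diagonalize $y$ and $y'$ over $F^s$. The differential then breaks up into $2\times2$ blocks of determinant $\pm(\omega-\omega')$, one for each unordered pair of roots with $\xi(\omega)\neq\xi(\omega')$. The product of these cancels the corresponding part of $|\disc P|^{1/2}$.

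What remains is the normalized weighted integral of $\phi_\alpha^-\otimes\phi_\beta^+$ over $S(F)\backslash R$. It factors over the blocks by Lemma \ref{ct}, whose analogue for split $E$ is obvious. On the block of $P^+$, the elements $\dot P(x)$ and $\dot P^+(x)$ differ by the norm $\prod Q_j(x)\bar Q_j(x)$, so the base points agree.
\end{proof}

For the layer $Z$ attached to (\ref{layer}) put
$$\sigma(Z)=\sigma^+(P^+)\,\sigma^-(P^-)\prod_jJ^{\rm lin}(Q_j).$$
Put $\sigma(Z)=0$ if $Z$ is a coset of a flat but is not a layer. By Proposition \ref{descent}, the formula
\begin{equation}\label{local_stab}
J(P,s;C)=\sum_{Z\in sB/C}\sigma(Z)
\end{equation}
always holds if $E$ is split. If $E$ is a field, it holds provided that (\ref{stable}) holds for the datum $(P^+,s)$.

\subsection{The splitting formula}
Now let $P\in\F[T]$. Call a family of flats $\mathbf C=(C_v)_{v\neq\infty}$ {\em transverse} if $B\to\prod_vB_v/C_v$ is an isogeny, and let $\deg\mathbf C$ be the degree of that isogeny. Then
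\begin{equation}\label{split}
J^\infty(P,s)=\sum_{\mathbf C\text{ transverse}}\deg\mathbf C\ \prod_{v\neq\infty}J_v(P,s;C_v).
\end{equation}

We recall the argument from \cite[\S7]{A88}. At almost all places, $J_v(P,s;C_v)$ and $\sigma_v(sC_v)$ equal $1$ if $C_v=B_v$ and vanish otherwise. So we may work with a finite set of places. The adelic polytope is the projection of $\prod\Pi(\Lambda_v)$ to $X^*(B)_\R$. Fix a generic $\xi\in\prod X_*(B_v)_\R$ and maximize $\xi$ on each fibre of this projection. A face consists of maxima exactly when its normal cone meets $\xi+X_*(B)_\R$. This affine space meets $\prod X_*(C_v)_\R$ in a single generic point when $\mathbf C$ is transverse, and misses it for every other family of the same or smaller dimension. The faces defined by these points therefore tile the adelic polytope under projection, up to measure zero. Projection multiplies their volumes by $\deg\mathbf C$, and (\ref{split}) follows.

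Put $\Sigma^\pm(P)=\sum_{\mathbf C\text{ transverse}}\prod_{v\neq\infty}\sigma_v(\pm C_v)$.

\begin{prop}\label{glob_stab}
Suppose that (\ref{local_stab}) holds for each factor in (\ref{split}). Then
$$J^\infty(P,s)=\sum\Sigma^+(P^+)\,\Sigma^-(P^-).$$
The sum is over the factorizations $P=P^+P^-$ in $\F[T]$ such that $sB$ contains the element which is $\pm1$ on the roots of $P^\pm$.
\end{prop}

\begin{proof}
The map $sB\to\prod sB_v/C_v$ is onto, with fibres of size $\deg\mathbf C$. Hence
$$J^\infty(P,s)=\sum_{s'\in sB}\ \sum_{\mathbf C\text{ transverse}}\ \prod_v\sigma_v(s'C_v).$$
Suppose that $s'$ takes a value $a\neq\pm1$. Consider the cocharacter of $B$ which is $\pm1$ where $s'=a^{\pm1}$, and $0$ elsewhere. It lies in $C_v$ whenever $s'C_v$ is a layer. So no transverse family contributes for $s'$.

Otherwise $s'$ corresponds to a factorization $P=P^+P^-$. The local layers through $s'$ are then the products $C_v^+\times(-C_v^-)$, where $C_v^\pm$ is a flat for $P^\pm$. Such a family is transverse exactly when $(C_v^+)$ and $(C_v^-)$ both are.
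\end{proof}

\section{Reductions}\label{red_sec}

\subsection{The induction}\label{ind_sub}
Fix $p$ and a type $(n,d)$ with $p>\max(2,n)$. From now until the end of section \ref{proof_sec}, {\em we assume Theorem \ref{main}, for all local fields of characteristic $p$, in the types $(n',d')$ with $n'<n$, or with $n'=n$ and $d'<d$.} The theorem is trivial if $P_+=1$ or $P_-=1$.

Let $\epsilon$ be the left side of (\ref{main_eq}) minus the right side. By induction, the element $\bJ(P_+,P_-)\bJ(1,1)-\bJ(P_+,1)\bJ(1,P_-)$ equals $\epsilon\,e_1\cdots e_d$. Dividing by $\bJ(1,1)$, we see that $\epsilon$ is also the difference of the two sides of (\ref{stable}).

By means of $\Delta$, we may regard $\epsilon$ as the value at $(\phi_\alpha,\phi_\beta)$ of a bilinear form $\epsilon(\phi,\phi')$ on invariant functions of bounded support in $\Herm_n$. On homogeneous functions this form vanishes unless
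\begin{equation}\label{degrees}
\deg\phi+\deg\phi'=\val P(0).
\end{equation}
So it suffices to prove that it vanishes on $\cS_n\times\cS_n$.

\subsection{Three lemmas}

\begin{lemma}\label{symmetry}
We have $\epsilon(\phi,\phi')=\eta(P_-(0))\,\epsilon(\phi',\phi)$.
\end{lemma}

\begin{proof}
In Definition \ref{J_def} replace $(c,\Lambda)$ by $(c/x,\Lambda^\vee)$. The dual of $\Lambda^\vee$ for $h_{c/x}$ is $x\Lambda$, so the two Gram matrices are interchanged. The weight is unchanged, and $\langle\kappa,c\rangle$ is multiplied by $\eta(P_-(0))$. In each product in (\ref{main_eq}), exactly one factor involves $P_-$.
\end{proof}

For a monic polynomial $Q$ with $0<\deg Q\leq n$, let $\mathsf m(Q)$ be the mean of its roots $\omega$, and let $\mathsf v(Q)$ be the mean of the $(\omega-\mathsf m(Q))^2$. These make sense because $p>n$.

\begin{lemma}\label{jordan}
Consider the unit pair and assume $P_\pm\neq1$. Then $\epsilon=0$ unless $P$ is integral and
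$$\mathsf m(P_-)\equiv\mathsf m(P/P_-),\qquad\mathsf v(P_-)\equiv\mathsf v(P/P_-)\pmod\varpi.$$
\end{lemma}

\begin{proof}
If $P$ is not integral, every product in (\ref{main_eq}) vanishes. If $P$ is integral and one of the congruences fails, then $P$ modulo $\varpi$ is not a power of an irreducible polynomial. By Hensel's lemma $P=P^\flat P^\sharp$, with nonconstant factors whose resultant is a unit. Every $x$-stable lattice then splits as $\Lambda^\flat\oplus\Lambda^\sharp$, and its polytope is a product. The base points correspond because units are norms. So each $\bJ$ is the product of those for $P^\flat$ and $P^\sharp$, and we conclude by induction on $n$.
\end{proof}

\begin{lemma}\label{rank_one}
For the unit pair and $n=2$ we have $\epsilon=0$.
\end{lemma}

\begin{proof}
We may assume $P_\pm=T-x_\pm$ with $x_\pm\in\cO$. The right side of (\ref{main_eq}) is $1$. Put $r=\val(x_+-x_-)$. Two classes $c$ give a split hermitian plane, and $\kappa$ takes opposite values on them.

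The self-dual lattices in the split plane are the vertices of one parity in the $(q+1)$-regular tree of its unitary group. The torus $S(F)$ fixes one vertex, whose parity distinguishes the two classes. The vertices stable under $x$ form the ball of radius $r$ about it, and $\cO_E[x]$ lies on the boundary. Hence the left side of (\ref{main_eq}) is
$$q^{-r}\Big((-1)^r+\sum_{j=1}^r(-1)^{r-j}(q+1)q^{j-1}\Big)=1.$$
\end{proof}

\section{Elementary functions}\label{elem_sec}

\subsection{Definition}
In this section $F=\F_\infty$ and $\psi=\psi_\infty$. Let $l$ be an \'etale $k$-algebra of the form
\begin{equation}\label{l}
l=k^{n_+}\times k^{n_-}\times l_1\times\dots\times l_d,
\end{equation}
where each $l_i$ is a field containing $k_2$. Let $n=\dim l$, $L=l\otimes_kF$ and $V=L\otimes_FE$. The results of this section and Proposition \ref{inversion} hold for any such $l$, and do not use the induction hypothesis.

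An element $X\in L$ has eigenvalues $X_\omega$, indexed by $\Omega=\mathrm{Hom}(l,\bar k)$. Write $P_X$ for its characteristic polynomial and $\delta(X)=|\disc P_X|$. Let $\cC\subset L^\times$ be the set of $X$ for which all $X_\omega-X_{\omega'}$ with $\omega\neq\omega'$ are nonzero and have even valuation. It is open and stable under multiplication by $t^2$. It is nonempty: in the $j$-th field factor, take $t^{2j}$ times a nonzero generator of the residue field.

For $X\in\cC$ we have $B_\infty=(\C^\times)^d$. We let $\kappa$ be $-1$ on $k^{n_-}$ and $1$ elsewhere. Since $\dot P_X(X)$ is a norm, we may take $h_c(u,u')=\tr(c\,\bar uu')$ for all $X\in\cC$ at once. Fix representatives $c$ for $\mathfrak D$, and let $\cO_V$ be the maximal order of $V$.

\begin{defn}
Let $s\in D_\infty$ and $\zeta\in C_c^\infty(\cC)$, and assume that $X\mapsto P_X$ is injective on the support of $\zeta$. The {\em elementary function} $f_{\zeta,s}$ takes the value
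$$\delta(X)^{-1/2}\,\langle s,c\rangle\,\zeta(X)$$
on the triples isomorphic to $(\cO_V,h_c,X)$ with $X\in\mathrm{supp}\,\zeta$, and vanishes on all other triples.
\end{defn}

\subsection{Orbital integrals}
Only the lattices in $S(F)\cO_V$ contribute to the orbital integral of $f_{\zeta,s}$ at $(h_c,X)$. Their polytopes are points. The orbital integral, normalized by $\delta(X)^{1/2}$, is therefore
\begin{equation}\label{elem_orb}
\langle s,c\rangle\,\zeta(X).
\end{equation}

\subsection{Fourier transforms}
For a function $f$ of triples, let $\hat f$ be its Fourier transform in the variable $x\in\mathfrak h(h)$, for $\psi(\tr xx')$ and the self-dual measure. We write $\mathfrak a^*$ for the dual of an $\cO$-lattice $\mathfrak a$.

Fix $Y^\circ\in\cC$. Given $X\in\cC$ and integers $m,N$, put $\mathfrak a=t^{-m}\cO_L$ and $Y_0=t^{2N}Y^\circ$, and let
\begin{equation}\label{zeta}
\zeta(X')=1_{\mathfrak a}(X'-X)\,\psi(-\tr Y_0(X'-X)).
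\end{equation}
Its Fourier transform on $L$ is $\hat\zeta(Y)=\vol(\mathfrak a)\,1_{\mathfrak a^*}(Y-Y_0)\,\psi(\tr XY)$.

\begin{prop}\label{elem_fourier}
If $m$ is large, and $N$ is large in terms of $m$, then
$$\widehat{f_{\zeta,\kappa}}=f_{\hat\zeta,\,(-1)^{n-1}\kappa}.$$
\end{prop}

\begin{proof}
We treat each $c$ separately. Let $U$ be the unitary group of $h_c$ and $U_0$ the stabilizer of $\cO_V$. Write $\mathfrak h(h_c)=L\oplus L^\perp$. Over $F^s$, an element $w\in L^\perp$ is a matrix $(w_{\omega\omega'})$ with zero diagonal.

By the inverse function theorem, every element of $\mathfrak h(h_c)$ near $X$ is conjugate, by an element of $U_0$ near $1$, to an element $X'\in L$ near $X$. The second order perturbation formula for eigenvalues shows that, near $X$, the orbit of $X'$ is the graph
\begin{equation}\label{graph}
w\longmapsto\big(X'-\rho_{X'}(w)+O(|w|^3),\ w\big),\qquad\rho_{X'}(w)_\omega=\sum_{\omega'\neq\omega}\frac{w_{\omega\omega'}w_{\omega'\omega}}{X'_\omega-X'_{\omega'}}.
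\end{equation}
The invariant measure on the graph is $a_c\,\delta(X)^{-1}dw$, with $a_c>0$ independent of $X$. The same holds near $Y^\circ$, and after scaling near $Y_0$. Note that
$$\tr(Y\rho_X(w))=Q_{X,Y}(w):=\sum_{\{\omega,\omega'\}}\frac{Y_\omega-Y_{\omega'}}{X_\omega-X_{\omega'}}\,w_{\omega\omega'}w_{\omega'\omega}.$$

Choose a lattice $\mathfrak l\subset L^\perp$ so small that two conditions hold. First, $\psi\circ Q_{X',Y^\circ}=1$ on $\mathfrak l$ for all $X'$ near $X$. Second, the integral of $\psi(-Q_{Y^\circ,X})$ over $\mathfrak l^*$ has reached its stable value \cite{We}. This choice is made before $m$ and $N$. Put
$$f=\zeta\otimes1_{t^{-N}\mathfrak l},\qquad\text{so that}\qquad\hat f=\vol(t^{-N}\mathfrak l)\ \hat\zeta\otimes1_{t^N\mathfrak l^*}.$$

For $w\in t^{-N}\mathfrak l$ and large $N$, we have $\rho_{X'}(w)\in\mathfrak a$. The cubic term in (\ref{graph}) changes the argument of $\psi$ in (\ref{zeta}) by $O(q^{-N})$. The quadratic term does not change the value of $\psi$, by the first condition on $\mathfrak l$. Thus the normalized orbital integral of $f$ at $X'$ is $a\,\zeta(X')$, where
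$$a=a_c\,\delta(X)^{-1/2}\vol(t^{-N}\mathfrak l).$$

Now take $w\in t^N\mathfrak l^*$ and $Y$ in a fixed bounded neighbourhood of $Y_0$. Then $|w|/|Y|=O(q^{-N})$, so the graph description applies. The term $\rho_Y(w)$ is bounded in terms of $\mathfrak l$ and $Y^\circ$ alone, so it lies in $\mathfrak a^*$ once $m$ is large. The cubic term has size $|w|^3/|Y|^2=O(q^{-N})$, and $\rho_Y(w)-\rho_{Y_0}(w)$ also tends to $0$ as $N$ grows. So the normalized orbital integral of $\hat f$ at $Y$ is
$$a_c\,\delta(Y_0)^{-1/2}\vol(t^{-N}\mathfrak l)\ \hat\zeta(Y)\int_{t^N\mathfrak l^*}\psi(-Q_{Y_0,X}(w))\,dw.$$
By the second condition on $\mathfrak l$, the integral is $\gamma_c\,(\delta(Y_0)/\delta(X))^{1/2}$, where $\gamma_c$ is the Weil index of $-Q_{Y_0,X}$. The orbital integral is therefore $a\,\gamma_c\,\hat\zeta(Y)$.

Average $f$ and $\hat f$ over $U_0$. On each $U$-orbit the averages are supported on a single $U_0$-orbit, which meets $L$. So they are determined by the orbital integrals just computed. The proposition follows once we know that $\gamma_c=\eta(\Nm c)^{n-1}$.

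The space $L^\perp$ is an orthogonal sum indexed by the Galois orbits of unordered pairs $\{\omega,\omega'\}$. Each summand is a plane over the field of definition $F'$ of the pair. On it, $w_{\omega\omega'}w_{\omega'\omega}$ is $c_\omega c_{\omega'}$ times the norm form of an unramified quadratic $F'$-algebra. The coefficients of $Q_{Y_0,X}$ have even valuation and $\psi$ has even conductor. So the summand has Weil index $(-1)^{\val(c_\omega c_{\omega'})}$ if that algebra is a field, and $1$ otherwise.

If $\omega,\omega'$ belong to the same factor of $l$, then $\val(c_\omega c_{\omega'})$ is even. If they belong to different factors, the algebra is $F'\otimes E$, which is a field only when both factors are $k$. There are $n_++n_-\equiv n\pmod 2$ such factors, and the other factors do not affect $\eta(\Nm c)$. Hence $\gamma_c=\eta(\Nm c)^{n-1}$.
\end{proof}

\section{The global identity}\label{glob_sec}

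\subsection{A trace formula}
Let $f=\bigotimes f_v$ be a function of adelic triples, equal to the unit pair at $v\neq0,\infty$. Assume that $f_0$ and $f_\infty$ are locally constant and compactly supported on the space of $(h,x)$ with $h$ nondegenerate. Assume also that $f_\infty$ and $\hat f_\infty$ are supported on operators $x$ with separable characteristic polynomial.

For $P\in\F[T]$, define $H:S(\A)\to X^*(B)_\R$ by $\Pi(u\Lambda)=\Pi(\Lambda)+H(u)$. Its image is a lattice $\mathcal L$. Put
$$\ell(P)=\frac{\vol(S(\F)\backslash\ker H)}{\mathrm{covol}(\mathcal L)\,|D/B|}.$$
This number is positive and is multiplicative in $P$.

\begin{prop}\label{TF}
The finite sum $\sum_P\ell(P)\sum_{s\in D/B}J_\A(P,s)$ has the same value for $f$ and for $\hat f$.
\end{prop}

\begin{proof}
An adelic lattice $\Lambda$ is a vector bundle on the projective line over $k_2$, hence a sum of line bundles. Let $a_1\ge\dots\ge a_n$ be their degrees, measured as logarithms of volumes, and put $A_j=\sum_{i\le j}(a_i-a_{n+1-i})$. Let $\Theta=(\Theta_0,\dots,\Theta_n)$ be a real vector with $\Theta_0=0$ and $\Theta_{n-j}=\Theta_j$, such that all $2\Theta_j-\Theta_{j-1}-\Theta_{j+1}$ are large. Call $\Lambda$ {\em bounded} if $A_j\le\Theta_j$ for all $j$. By Poisson summation in $x$, the finite sum
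\begin{equation}\label{trunc}
\sum_{\Lambda\text{ bounded}}\frac1{|\mathrm{Aut}\,\Lambda|}\sum_{(h,x)\text{ rational}}f(\Lambda,h,x)
\end{equation}
is unchanged when $f$ is replaced by $\hat f$. Here $\Lambda$ runs over isomorphism classes of bundles.

Suppose that $(\Lambda,h,x)$ is in the support of $f$ or $\hat f$. We claim that $\Lambda$ is bounded if and only if
\begin{equation}\label{stab_cond}
\deg W-\deg(V/W^\perp)\le\Theta_{\dim W}
\end{equation}
for every $x$-stable isotropic subspace $W$. The left side is at most $A_{\dim W}$, which gives one implication.

For the other, note that the poles of $h$, $h^{-1}$ and $x$ are bounded by a fixed divisor. So there is a constant $c_0$ such that the component of $x$ from the $i$-th to the $i'$-th summand vanishes if $a_i-a_{i'}>c_0$, and $h$ pairs these summands trivially if $a_i+a_{i'}>c_0$. By the nondegeneracy of $h$ and $h^{-1}$, we may also assume $|a_i+a_{n+1-i}|\le c_0$. If $\Lambda$ is not bounded, choose $1\le j\le n/2$ with $A_j-\Theta_j$ maximal. Then
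$$(a_j-a_{j+1})+(a_{n-j}-a_{n-j+1})\ge2\Theta_j-\Theta_{j-1}-\Theta_{j+1}.$$
The two terms on the left differ by at most $2c_0$, so $a_j-a_{j+1}$ is large. Hence the sum $W$ of the first $j$ summands is $x$-stable, and $W^\perp$ is the sum of the first $n-j$ summands. This $W$ violates (\ref{stab_cond}), and the claim is proved.

The $x$-stable isotropic subspaces are the spaces $V_{-1}$, for the $\lambda\in X_*(B)$ with values in $\{0,\pm1\}$. For such a subspace the left side of (\ref{stab_cond}) is $-H_\Lambda(\lambda)$. So, for $u\in S(\A)$, the lattice $u\Lambda$ is bounded exactly when $-H(u)$ lies in the polytope $\Pi_\Theta(\Lambda)$ defined by
$$\langle\lambda,\cdot\rangle\le H_\Lambda(\lambda)+\Theta_{\dim V_{-1}}\qquad\text{for all such }\lambda.$$
This is a simple polytope, with one vertex $Y_\nu$ for each chamber $\nu$. Each $Y_\nu$ is a surjective affine function of $\Theta$ with rational linear part. The volume of $\Pi_\Theta(\Lambda)$ is a polynomial in $\Theta$, whose value at $\Theta=0$ is $\vol\Pi(\Lambda)$.

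Now unfold (\ref{trunc}). Only finitely many rational orbits occur, each with finitely many $\Lambda$ modulo $S(\A)$. We obtain the sum of their orbital integrals, taken with the weight
$$\vol(S(\F)\backslash\ker H)\cdot|\mathcal L\cap\Pi_\Theta(\Lambda)|.$$

It remains to pass from lattice points to volumes. By Brion's formula \cite{Br},
$$\sum_{Y\in\mathcal L\cap\Pi_\Theta(\Lambda)}e^{\langle\lambda,Y\rangle}=\sum_\nu e^{\langle\lambda,Y_\nu\rangle}g_\nu(\lambda,Y_\nu).$$
Here $g_\nu(\lambda,Y_\nu)$ is the meromorphic continuation of the sum of $e^{\langle\lambda,Y-Y_\nu\rangle}$ over the lattice points $Y$ of the tangent cone at $Y_\nu$. It is $\mathcal L$-periodic in $Y_\nu$, with denominator independent of $Y_\nu$. Its mean value is the corresponding integral over the cone, divided by $\mathrm{covol}(\mathcal L)$. Take the constant term at $\lambda=0$ along a generic line. We find that $|\mathcal L\cap\Pi_\Theta(\Lambda)|$ is a polynomial in $\Theta$ with periodic coefficients. Replacing these coefficients by their means gives $\vol\Pi_\Theta(\Lambda)/\mathrm{covol}(\mathcal L)$.

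All the coefficients which occur have a common period lattice. A polynomial with periodic coefficients which vanishes on a translate of an open cone has zero coefficients. So in the equality between the sums (\ref{trunc}) for $f$ and $\hat f$, we may take means and then put $\Theta=0$. Finally, the rational classes $c$ are detected among the adelic ones by $|D/B|^{-1}\sum_s\langle s,c\rangle$, and $\prod_v|\disc P|_v=1$.
\end{proof}

\subsection{The inversion formula}
Let $l$ be as in (\ref{l}). At the place $0$ take $\phi\in\cS_n$ and an invariant Schwartz function $\phi'$. For $X\in\cC$ with $P_X\in\F[T]$, write $D_X\subset D_\infty$ and $B_X\subset B_\infty$ for the global groups attached to $P_X$, and put
$$\cN(X;\phi,\phi')=\ell(P_X)\sum_{s\in(D_X\cap\kappa B_\infty)/B_X}J^\infty(P_X,s).$$
Put $\cN(X;\phi,\phi')=0$ if $P_X\notin\F[T]$. On the support of $\cN$, the coefficients of $P_X$ lie in a fixed fractional ideal of $k[t]$. So this support is closed and discrete in $\cC$.

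\begin{prop}\label{inversion}
Let $X\in\cC$. If $m$ is large, and $N$ is large in terms of $m$, then
\begin{equation}\label{inv_eq}
\cN(X;\phi,\phi')=\vol(\mathfrak a)\sum_{Y\in Y_0+\mathfrak a^*}\cN(Y;\phi^*,\cF\phi')\,\psi_\infty(\tr XY).
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{TF} with $f_0=\phi\otimes\phi'$ and $f_\infty=f_{\zeta,\kappa}$, for $\zeta$ as in (\ref{zeta}). The polytope at $\infty$ is a point. By (\ref{elem_orb}), the sum over $c\in\mathfrak D_\infty$ picks out the $s\in\kappa B_\infty$. So the value for $f$ is $|\mathfrak D_\infty|\sum_{X'}\zeta(X')\cN(X';\phi,\phi')$. For large $m$ only $X'=X$ can contribute.

The unit pair is its own Fourier transform. At $0$, the self-dual measure on $\mathfrak h(h)$ is $|\det(h|\Lambda)|^{-n}$ times the standard measure in the variable $hx|\Lambda$. It follows that
$$\hat f_0(\Lambda,h,x)=\phi(h|\Lambda^\vee)\,|\det(h|\Lambda)|^{-n}\,\cF\phi'(hx|\Lambda^\vee).$$
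By Proposition \ref{elem_fourier}, the place $\infty$ now picks out the $s\in(-1)^{n-1}\kappa B_\infty$. Replacing $s$ by $(-1)^{n-1}s$ multiplies the test function at each finite place by $\eta_v(\det h)^{n-1}$. This factor is $1$ on the support for $v\neq0$. Finally, replace $\Lambda$ by $\Lambda^\vee$ at $0$, which does not change the weight. By (\ref{star}) the test function at $0$ becomes $\phi^*\otimes\cF\phi'$. So the value for $\hat f$ is $|\mathfrak D_\infty|\sum_Y\hat\zeta(Y)\cN(Y;\phi^*,\cF\phi')$.
\end{proof}

\subsection{The global error term}
We return to the induction, and let $l$ have the type $(n,d)$ fixed in \ref{ind_sub}. At $0$ we use $\phi_\alpha\otimes\phi_\beta$, where $\alpha$ is a Laurent polynomial and the functions $\phi_\beta$ are Schwartz. We need three kinds of $\beta$: the series $(1-z)^{-1}$, Laurent polynomials, and the Fourier transforms of Laurent polynomials given by (\ref{fe}).

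Write $X=(X_+,X_-,X_1,\dots,X_d)$ according to (\ref{l}), and put
$$\cE(X)=\sum_I\Big(\cN(X_+,X_-,X_I)\,\cN(X_{I^c})-\cN(X_+,X_I)\,\cN(X_-,X_{I^c})\Big).$$
Each $\cN$ is formed for the corresponding factor of $l$, and equals $1$ for the empty factor. Formula (\ref{inv_eq}) is compatible with products. Hence {\em $\cE$ also satisfies (\ref{inv_eq}).}

Call $X\in\cC$ {\em adapted} if $P_X\in\F[T]$ and $\kappa B_\infty\subset D_X$. For such $X$, call a finite place $v$ {\em critical} if it is inert and $B_v=B_\infty$. At a critical place, $(P_X,\kappa)$ is a datum of type $(n,d)$, and we write $\epsilon_v(X)$ for its error term.

\begin{prop}\label{error}
{\rm (1)} If $X$ is not adapted, then $\cE(X)=0$.

{\rm (2)} Suppose that $X$ is adapted and that $\epsilon_v(X)=0$ at every critical $v\neq0$. If $0$ is not critical, then $\cE(X)=0$. If $0$ is critical, then
$$\cE(X)=A(X)\,\epsilon_0(X).$$
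Here $A(X)$ does not depend on $\alpha,\beta$, and is positive if $P_X$ is integral away from $0$ and $\infty$.
\end{prop}

\begin{proof}
Put $S^\pm(X)=\ell(P_X)\Sigma^\pm(P_X)$ if $P_X\in\F[T]$, and $S^\pm(X)=0$ otherwise. Suppose that we substitute the right side of (\ref{local_stab}) for every factor in (\ref{split}). By Proposition \ref{glob_stab}, $\cN(X)$ becomes
\begin{equation}\label{SS}
\sum_IS^+(X_+,X_I)\,S^-(X_-,X_{I^c}),
\end{equation}
and likewise for the factors of $l$. Both halves of $\cE(X)$ then become
$$\sum S^+(X_+,X_{I_1})\,S^-(X_-,X_{I_2})\,S^+(X_{I_3})\,S^-(X_{I_4}),$$
summed over the ordered partitions of $\{1,\dots,d\}$ into four possibly empty subsets. We may assume $n_\pm>0$, since otherwise $\cE$ and the $\epsilon_v$ vanish identically. Then the substitution is valid by induction in every factor of $\cE(X)$ except $\cN(X)$ itself. So $\cE(X)$ is the difference between $\cN(X)$ and (\ref{SS}).

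By induction, (\ref{local_stab}) can fail for $P_X$ only if $v$ is inert, $C_v=1$, and $\dim B_v\ge d$. But a transverse family satisfies
$$\sum_v\dim B_v/C_v=\dim B_X\le d.$$
So a failure forces $B_X=B_v=B_\infty$, and $C_{v'}=B_{v'}$ for all $v'\neq v$. If $B_X=B_\infty$, the sum defining $\cN(X)$ is empty unless $X$ is adapted. This proves (1). It also proves (2), with
$$A(X)=\ell(P_X)\prod_{v\neq0,\infty}\sigma_v(\kappa B_v).$$

Each $\sigma_v(\kappa B_v)$ is a product of unweighted integrals of the unit pair, taken with $s=1$ or $s=-1$. The existence of a self-dual lattice forces $\eta(\Nm c)=1$, so all their terms are nonnegative. For an integral polynomial, the lattice $\cO_E[x]$ gives a positive term.
\end{proof}

\begin{lemma}\label{globalize}
Let a datum of type $(n,d)$ over $\F_0=k((t))$ be given. Choose $l$ with $n_\pm=\deg P_\pm$ and $[l_i:k]=\deg P_i$. Then there is an adapted $X\in\cC$, with $P_X$ integral away from $0$ and $\infty$, for which $0$ is critical and the datum at $0$ is as close as we wish to the given one. We may also require that a given nonzero homogeneous polynomial on $L$ does not vanish at $X$.
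\end{lemma}

\begin{proof}
Write $P_i=Q_i\bar Q_i$. Choose $X^\circ\in\cC$ at which the homogeneous polynomial does not vanish. Consider the characteristic polynomials of $X^\circ_\pm$ over $\F_\infty$ and of the $X_i^\circ$ over $k_2\F_\infty$.

Replace the $j$-th non-leading coefficient of each of $P_\pm$ and $Q_i$ by an element $a_j$ of $k[t,t^{-1}]$, respectively $k_2[t,t^{-1}]$. We ask that $a_j$ be close at $0$ to the original coefficient, and that $t^{-2Mj}a_j$ be close at $\infty$ to the corresponding coefficient for $X^\circ$. For large $M$ the two conditions involve disjoint sets of powers of $t$, so both can be met. By Hensel's lemma the new polynomials come from an $X$ with $t^{-2M}X$ close to $X^\circ$. This $X$ is adapted, and $0$ is critical by Krasner's lemma.
\end{proof}

\section{Proof of the main theorem}\label{proof_sec}

Every local field of characteristic $p$ has the form $\F_0=k((t))$. Fix a datum of type $(n,d)$ over it, with $P_\pm\neq1$.

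\subsection{The unit pair}\label{unit_sub}
We use the unit pair at every finite place. By Lemmas \ref{jordan} and \ref{rank_one}, we may assume that $P$ is integral and that $n\ge3$. Then
$$\mathsf u(X)=\mathsf v(P_{X_-})-\mathsf v(P_X/P_{X_-})$$
is a nonzero quadratic form in $X$. Choose $X$ as in Lemma \ref{globalize}, with $\mathsf u(X)\neq0$. Both $\mathsf u(X)$ and the coefficients of $P_X$ lie in $k[t]$.

For $b\in k[t]$, let $X^b$ be obtained from $X$ by adding $b$ to $X_-$. If $b$ has large even degree, then $X^b$ lies in $\cC$ and is adapted, and $0$ is critical for it.

\begin{lemma}\label{periodic}
For such $b$, the number $\cE(X^b)$ does not depend on $b$.
\end{lemma}

\begin{proof}
Apply (\ref{inv_eq}) to $\cE$ at two such points, with the same $m$ and $N$. The term indexed by $Y$ depends on $b$ only through the scalar $\psi_\infty(b\tr Y_-)$. Suppose that $\cE(Y)\neq0$. Then $Y$ is adapted by Proposition \ref{error}(1), so $\tr Y_-\in\F$. Moreover $Y$ is integral at all finite places, so $b\tr Y_-\in k[t]$. But $\psi_\infty$ is trivial on $k[t]$.
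\end{proof}

We have $\mathsf u(X^b)=\mathsf u(X)$. By Lemma \ref{jordan}, $\epsilon_v(X^b)$ can be nonzero only if $v$ divides $\mathsf u(X)$ and
\begin{equation}\label{bad}
b\equiv\mathsf m(P_X/P_{X_-})-\mathsf m(P_{X_-})\pmod v.
\end{equation}
Only finitely many places divide $\mathsf u(X)$. Use the Chinese remainder theorem to choose $b$ and $b'$ of large even degree, such that (\ref{bad}) fails for both at each of these places other than $0$. At $0$, we ask that $b$ be divisible by a high power of $t$, and that (\ref{bad}) fail for $b'$. Proposition \ref{error}(2) and Lemma \ref{periodic} give
$$A(X^b)\,\epsilon_0(X^b)=\cE(X^b)=\cE(X^{b'})=0,\qquad A(X^b)>0.$$
The datum of $X^b$ at $0$ is arbitrarily close to the given one, and $\epsilon$ is locally constant. This proves the theorem in type $(n,d)$ for the unit pair, over every local field of characteristic $p$.

\subsection{End of proof}
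The hypothesis on the places $v\neq0$ in Proposition \ref{error}(2) is now always satisfied. Say that $(\phi,\phi')$ {\em matches} if $\epsilon(\phi,\phi')=0$ for every datum of type $(n,d)$ over $\F_0$.

\begin{lemma}\label{fourier_step}
Let $\phi,\phi'\in\cS_n$. If $(\phi^*,\phi')$ matches, then so does $(\phi,\cF\phi')$.
\end{lemma}

\begin{proof}
Let $X$ be as in Lemma \ref{globalize}. First take $\phi=\phi_\alpha$ and $\phi'=\phi_\beta$, for arbitrary Laurent polynomials $\alpha,\beta$. Formula (\ref{inv_eq}) for $\cE$ and Proposition \ref{error} give
$$A(X)\,\epsilon_0(X;\phi,\cF\phi')=\vol(\mathfrak a)\sum_YA(Y)\,\epsilon_0(Y;\phi^*,\phi')\,\psi_\infty(\tr XY).$$
Here $Y$ runs over the adapted elements of $Y_0+\mathfrak a^*$ for which $0$ is critical. Both sides are bilinear in $(\phi,\phi')$, and the $\phi_\alpha$ span $\cS_n$. So the identity holds for any given $\phi,\phi'\in\cS_n$, once $m$ and $N$ are large enough. Under our hypothesis its right side vanishes. Since $A(X)>0$, we conclude by local constancy.
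\end{proof}

Suppose that $\phi$ is homogeneous and that $(\phi,\phi')$ matches. By (\ref{degrees}), we may then replace $\phi'$ by any of its homogeneous components. In particular \ref{unit_sub} shows that $(1_0,1_0)$ matches.

Since $1_0^*=1_0$, Lemmas \ref{fourier_step} and \ref{generate} now show that $(1_0,\phi')$ matches for every $\phi'\in\cS_n$. By Lemma \ref{symmetry}, $(\phi,1_0)$ matches for every $\phi\in\cS_n$.

Finally, let $\mathcal V$ be the space of $\phi'\in\cS_n$ such that $(\phi,\phi')$ matches for all $\phi\in\cS_n$. We have just seen that $1_0\in\mathcal V$. Lemma \ref{fourier_step}, applied to homogeneous $\phi$, shows that $\mathcal V$ satisfies the other hypothesis of Lemma \ref{generate}. Hence $\mathcal V=\cS_n$. This completes the induction, and Theorem \ref{main} is proved. \qed

\section{Friedberg--Jacquet varieties and $p$-adic fields}\label{cor_sec}

\subsection{Proof of Corollary \ref{FJ_cor}}
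In both cases the weight is the restriction of Arthur's weight for $U_{2n}$. Rescaling all polytopes by a common factor does not affect (\ref{main_eq}), so we may ignore a factor $2$.

The tangent space of $U_{2n}/\GL_n(E)$ is $\Herm_n\times\Herm_n$ with the action (\ref{action}). The polytope of the self-dual lattice $\Lambda\oplus\Lambda^\vee$ is a translate of $2\Pi(\Lambda)$. So this case is Theorem \ref{main} with $\alpha=\beta=(1-z)^{-1}$.

The tangent space of $U_{2n}/U_n\times U_n$ consists of the linear maps $A$ between two hermitian spaces of dimension $n$. If $A$ is invertible, it identifies them with $(V,h_c)$ and $(V,h_{cx})$, where $x=A^*A$. The weighted $\kappa$-orbital integral is given by Definition \ref{J_def} with the following change. The inner sum runs over pairs $\Lambda_0\subset\Lambda_1$, self-dual for $h_c$ and $h_{cx}$ respectively. The polytope is $\Pi_{1/2}$, where
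$$\Pi_\theta=(1-\theta)\Pi(\Lambda_0)+\theta\,\Pi(\Lambda_1).$$

We claim that the integral formed with $\Pi_\theta$ does not depend on $\theta\in[0,1]$. The derivative of $\vol\Pi_\theta$ is
$$\sum_\lambda\big(H_{\Lambda_1}(\lambda)-H_{\Lambda_0}(\lambda)\big)\vol(\Pi_\theta^\lambda).$$
Here $\lambda$ runs over the nonzero cocharacters with values in $\{0,\pm1\}$, and $\Pi_\theta^\lambda$ is the corresponding facet. The term for $\lambda$ depends only on the graded pair $\gr\Lambda_0\subset\gr\Lambda_1$. We apply the Iwasawa decomposition of $U_n\times U_n$ as in Proposition \ref{descent}. The Jacobian is again the product of the $|\omega-\omega'|$ with $\lambda(\omega)\neq\lambda(\omega')$. The constant term of the characteristic function of the integral points is the same function for the Levi subgroup. So the contributions of $\lambda$ and $-\lambda$ become sums over the same graded pairs, with the same multiplicities. For graded lattices $H_\Lambda(-\lambda)=-H_\Lambda(\lambda)$, and the two contributions cancel. This proves the claim.

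We may therefore take $\theta=0$. The integral is then that of Definition \ref{J_def}, where $\phi=1_0$ and $\phi'(h|\Lambda)$ is the number of self-dual lattices containing $\Lambda$. Thus
$$\phi'(y)=\sum_g1_0\big((g^*)^{-1}yg^{-1}\big),$$
with $g$ running over the nonsingular integral matrices modulo $K_n$ on the left. There are $q^{2\sum(j-1)r_j}$ upper triangular representatives with diagonal $(\varpi^{r_j})$. Each contributes to $M(\phi',z)$ the amount
$$M(1_0,z)\prod_jq^{-2nr_j}(q\tau^{j-n}z_j)^{2r_j}.$$
By Proposition \ref{hironaka}, the transform of $\phi'$ is $\prod(1-z_j^2)^{-1}$. So this case is Theorem \ref{main} with $\alpha=1$ and $\beta=(1-z^2)^{-1}$. \qed

\subsection{Proof of Corollary \ref{padic_cor}}
The preceding subsection is valid in any characteristic, so it suffices to transfer Theorem \ref{main}. We use the theorem of Cluckers and Loeser \cite{ClL}: for a given constructible motivic function and large $p$, whether it vanishes identically over $F$ depends only on the residue field of $F$. Integrals with parameters of such functions are again of this kind. We check that $\epsilon$ is such a function, as is done in \cite{CHL} for Arthur's lemma.

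Let $\phi^\nu\in\cS_n$ have as transform the monomial symmetric function with exponent $\nu\in\mathbb Z^n$. It suffices to treat $\epsilon(\phi^\nu,\phi^{\nu'})$. We take as parameters $\nu$, $\nu'$, a nonsquare unit defining $E$, and the coefficients of $P_\pm$ and of the $Q_i$, where $P_i=Q_i\bar Q_i$. The function $\Delta\phi^\nu$ is the sum of the $\phi^{\nu_1}\otimes\phi^{\nu_2}$ over the splittings of the multiset $\nu$. By the raising operator formula and the duality relations for Hall--Littlewood functions \cite[III.2, III.4]{Mac}, the value $\phi^\nu(\varpi^\mu)$ is a sum, over a Presburger family of finite sets, of powers of $\tau$ times finitely many fixed polynomials in $\tau$. So it is constructible in $(\nu,\mu)$.

Next, $J(P,\kappa)$ is an integral over the fibre above $P$ of the characteristic polynomial map on $\Herm_n\times\Herm_n$. Our measure differs from $|dy\,dy'/dP|$ by two factors. One is the volume of $K_n$, which is an invertible constructible constant. The other depends only on $L$ and is multiplicative in $L$, so it cancels from (\ref{main_eq}).

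The sign $\langle\kappa,c\rangle$ is the value of $\eta$ on the product of the determinant of $h$ on $\ker P_-(x)$ and the resultant of $P_-$ and $P/P_-$. Finally, the weight is $(\log q)^d$ times a polynomial with rational coefficients in the relative lengths of the lattices $\gr_r\Lambda$ attached to the various chambers. These lengths are definable. Hence the transfer theorem applies, with a bound depending only on $n$. \qed

\begin{thebibliography}{CHL}

\bibitem[A88]{A88} J. Arthur, {\em The invariant trace formula I. Local theory}, J. Amer. Math. Soc. {\bf 1} (1988).

\bibitem[A99]{A99} J. Arthur, {\em On the transfer of distributions: weighted orbital integrals}, Duke Math. J. {\bf 99} (1999).

\bibitem[A02]{A02} J. Arthur, {\em A stable trace formula I. General expansions}, J. Inst. Math. Jussieu {\bf 1} (2002).

\bibitem[Br]{Br} M. Brion, {\em Points entiers dans les poly\`edres convexes}, Ann. Sci. \'Ecole Norm. Sup. {\bf 21} (1988).

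\bibitem[Ch]{Ch} P.-H. Chaudouard, {\em Sur certaines identit\'es endoscopiques entre transform\'ees de Fourier}, J. Reine Angew. Math. {\bf 585} (2005).

\bibitem[CL]{CL} P.-H. Chaudouard and G. Laumon, {\em Le lemme fondamental pond\'er\'e I, II}, Compos. Math. {\bf 146} (2010); Ann. of Math. {\bf 176} (2012).

\bibitem[CHL]{CHL} R. Cluckers, T. Hales and F. Loeser, {\em Transfer principle for the fundamental lemma}, in: On the stabilization of the trace formula, International Press, 2011; arXiv:0712.0708.

\bibitem[ClL]{ClL} R. Cluckers and F. Loeser, {\em Constructible exponential functions, motivic Fourier transform and transfer principle}, Ann. of Math. {\bf 171} (2010).

\bibitem[H]{H} T. Haines, {\em Base change for Bernstein centers of depth zero principal series blocks}, Ann. Sci. \'Ecole Norm. Sup. {\bf 45} (2012).

\bibitem[HD]{HD} C. Halleck-Dub\'e, {\em The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

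\bibitem[HL]{HL} T. Hameister and S. Leslie, {\em Relative Hitchin fibrations and endoscopy for unitary Friedberg--Jacquet varieties}, arXiv:2610.30366.

\bibitem[Hi98]{Hi98} Y. Hironaka, {\em Local zeta functions on hermitian forms and its application to local densities}, J. Number Theory {\bf 71} (1998).

\bibitem[Hi99]{Hi99} Y. Hironaka, {\em Spherical functions and local densities on hermitian forms}, J. Math. Soc. Japan {\bf 51} (1999).

\bibitem[Lab]{Lab} J.-P. Labesse, {\em Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable}, Duke Math. J. {\bf 61} (1990).

\bibitem[LN]{LN} G. Laumon and B. C. Ng\^o, {\em Le lemme fondamental pour les groupes unitaires}, Ann. of Math. {\bf 168} (2008).

\bibitem[Le]{Le} S. Leslie, {\em The endoscopic fundamental lemma for unitary Friedberg--Jacquet periods}, Ann. of Math. {\bf 201} (2025).

\bibitem[Li]{Li} H. Li, {\em On certain identities between Fourier transforms of weighted orbital integrals on infinitesimal symmetric spaces of Guo--Jacquet}, preprint.

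\bibitem[Mac]{Mac} I. G. Macdonald, {\em Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[MW]{MW} Z. Mao and C. Wan, {\em A local Fourier-transform proof of Offen's spherical transfer theorem}, arXiv:2610.40819.

\bibitem[N]{N} B. C. Ng\^o, {\em Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES {\bf 111} (2010).

\bibitem[W]{W} J.-L. Waldspurger, {\em Le lemme fondamental implique le transfert}, Compositio Math. {\bf 105} (1997).

\bibitem[We]{We} A. Weil, {\em Sur certains groupes d'op\'erateurs unitaires}, Acta Math. {\bf 111} (1964).

\end{thebibliography}

\end{document}
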